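\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,float,algorithm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\loss}{\operatorname{loss}}
\newcommand{\gain}{\operatorname{gain}}

\title{Multiobjective Submodular Partitioning in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given value oracles for $k$ submodular functions $f_1,\dots,f_k$ on $n$ elements, we seek a partition $(V_1,\dots,V_q)$ into $q$ non-empty parts that makes all the sums $\sum_i f_j(V_i)$ small. This problem contains both multiobjective hypergraph min-cut and submodular $q$-partition. For all fixed $k$ and $q$, we show that the Pareto front has $n^{O(\log n)}$ points, and we compute it deterministically in $n^{O(\log n)}$ time. The functions need not be symmetric, monotone or integral. We also give a randomized PTAS for the budgeted version. Chandrasekaran, Chekuri and Zhu recently gave a randomized quasi-polynomial algorithm and a PTAS for two parts and explicit hypergraph cut functions. Our algorithms extend these guarantees to any fixed number of parts and to arbitrary submodular functions.
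\end{abstract}

\section{Introduction}
Let $V$ be a set of $n$ elements. A function $f:2^V\to\R$ is \emph{submodular} if $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B\subseteq V$. We assume $f(\emptyset)=0$, which can be arranged by subtracting a constant. A \emph{$q$-partition} is a partition $P=(V_1,\dots,V_q)$ of $V$ into $q$ non-empty parts. Its cost is
\[
c_f(P):=\sum_{i=1}^q f(V_i)-f(V)\ \ge 0 .
\]
Given submodular functions $f_1,\dots,f_k$, we write $c_j$ for $c_{f_j}$. A $q$-partition $Q$ \emph{dominates} $P$ if $c_j(Q)\le c_j(P)$ for all $j\in[k]$. The \emph{Pareto front} is the set of coordinatewise minimal vectors $(c_1(P),\dots,c_k(P))$.

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\textbf{$k$-Objective Submodular $q$-Partition.}

\textbf{Given:} Value oracles for submodular $f_1,\dots,f_k:2^V\to\R$, and an integer $2\le q\le n$.

\textbf{Goal:} Compute the Pareto front, with a $q$-partition attaining each of its points.
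\end{minipage}}
\end{center}

We ask for one partition per point because exponentially many partitions can have the same costs. Already in graphs, the problem is NP-hard if $q$ is part of the input \cite{GH94} or if $k$ is \cite{AZ06}. We therefore think of both as constants.

\paragraph{Motivation.}
Minimum cut with prescribed terminals becomes NP-hard when a second objective is added \cite{PY00}, and also when a third terminal is added \cite{DJPSY94}. Global minimum cut in graphs survives both changes: it is tractable with any fixed number of objectives \cite{AZ06} and with any fixed number of parts \cite{GH94}. Two lines of work ask how much of this is due to submodularity alone.

\paragraph{Several objectives.}
Multiobjective min-cut is solvable in polynomial time in graphs and in hypergraphs of constant rank \cite{AZ06,AMR17,BCX23}. Hypergraphs of arbitrary rank can have exponentially many near-minimum cuts, and the methods of these papers break down. For this case, Chandrasekaran, Chekuri and Zhu \cite{CCZ26} find a cut that meets $k$ given budgets in randomized time $m^{O(k\log n)}$, where $m$ is the number of hyperedges. They also give a PTAS. Both algorithms sample, contract and delete hyperedges, so they need the hypergraph explicitly.

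\paragraph{Several parts.}
For one submodular function, polynomial-time algorithms have been given for $q=2$ \cite{Que98}, $q=3$ \cite{OFN12}, $q=4$ \cite{HLMSX23} and, very recently, $q=5$ \cite{LSX26}. The algorithms for $q\ge 3$ analyze how an optimal partition can cross a partition with fewer parts. Hypergraph $q$-cut is a special case that is polynomial for every fixed $q$ \cite{CXY21,CC22}.

\subsection{Results}
We treat any number of objectives and any number of parts together. Running times count oracle calls and arithmetic operations.

\begin{theorem}[Quasi-polynomial time algorithm]\label{thm:qp}
There is a deterministic algorithm that runs in time $(kn)^{k\,q^{O(1)}\log n}$ and outputs a list of $q$-partitions such that every $q$-partition is dominated by a member of the list. In particular, for fixed $k$ and $q$, the Pareto front has $n^{O(\log n)}$ points and can be computed in $n^{O(\log n)}$ time.
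\end{theorem}

The bound does not depend on the values of the functions. It remains quasi-polynomial when $k$ and $q$ are polylogarithmic in $n$.

\begin{theorem}[PTAS]\label{thm:ptas}
Fix $k$, $q$ and $\varepsilon\in(0,1)$. There is a randomized polynomial-time algorithm that takes $f_1,\dots,f_k$ and budgets $b_1,\dots,b_k>0$, and returns either FAIL or a $q$-partition $Q$ with $c_j(Q)\le(1+\varepsilon)b_j$ for all $j$. If some $q$-partition $P$ has $c_j(P)\le b_j$ for all $j$, then the algorithm returns a partition with probability at least $n^{-(kq/\varepsilon)^{O(1)}}$.
\end{theorem}

Polynomially many repetitions make the failure probability small. We do not obtain an exact polynomial-time algorithm. Also, for hypergraph min-cut, the PTAS of \cite{CCZ26} has a better dependence on $\varepsilon$ than ours.

\subsection{Applications}
\paragraph{Hypergraphs.}
Choose a head in each hyperedge, and let $f(Z)$ be the cost of the hyperedges that have their head in $Z$ and are not contained in $Z$. This function is submodular, and $c_f(P)$ is the cost of the hyperedges crossing $P$ \cite{OFN12}. The ordinary cut function instead charges a crossing hyperedge once for each part that it meets. Our theorems apply to any mixture of such objectives, in any rank. For $q=2$, Theorem~\ref{thm:qp} gives a deterministic counterpart of the exact algorithm of \cite{CCZ26} that handles all budget vectors at once.

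\paragraph{Functions without hyperedges.}
If $f$ is the joint entropy of a family of random variables, then $c_f(P)$ is the total correlation between the $q$ groups. So, given entropy oracles, we can find the grouping that is closest to independent in the worst case over $k$ distributions. Rank functions of $k$ matroids are another example.

\paragraph{Combining the objectives.}
A scan of the list in Theorem~\ref{thm:qp} minimizes any given non-decreasing function of $(c_1,\dots,c_k)$, with or without budgets. The same list contains an optimal $q$-partition for every non-negative combination $\sum_j\lambda_jf_j$.

\subsection{Techniques}
Fix a target partition $P$. We maintain a partition of $V$ into \emph{blocks}, each inside one part of $P$, together with a list of the parts that each block may belong to. Suppose that these lists do not yet reveal a union of parts. We then compare $P$ with partitions that consist of $q-1$ single blocks and one remainder. If one of these dominates $P$, we are done. Otherwise each of them loses to $P$ in some objective, and we work with the objective that occurs most often. For two parts, this way of choosing an objective appears in \cite{BCX23,CCZ26}, following \cite{AMR17}.

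There are two difficulties. The margin by which $P$ wins can be arbitrarily small compared with its cost, and there are no hyperedges to sample. We use three ingredients.
\begin{enumerate}[leftmargin=2em]
\item After deleting $q-1$ blocks and conditioning on $q-1$ others, the cost of $P$ is at most the cost of moving a few single blocks between parts (Lemma~\ref{lem:exchange}). In this minor we can afford to lose constant factors.
\item The chain rule defines weights on pairs of blocks, and we contract pairs at random according to these weights. Most blocks put little weight where contraction would damage $P$, provided that random groups of blocks can be separated cheaply (Lemmas~\ref{lem:contract} and~\ref{lem:loss}).
\item Three tests, each specified by a constant number of blocks, shorten many lists in the cases where contraction does not help (Lemma~\ref{lem:test}).
\end{enumerate}
For fixed $k$ and $q$, each round has polynomially many choices and makes constant-factor progress. Hence $O(\log n)$ rounds suffice.

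Several of the tools are borrowed. Random contraction is due to Karger \cite{Kar93}. Guessing a few terminals, finding a union of parts and recursing is the strategy of \cite{GH94,CC22}. Our weights are the marginal values of Edmonds' greedy algorithm \cite{Edm70}. Conditioning on a random number of samples, as in Lemma~\ref{lem:loss}, is the device behind correlation rounding \cite{BRS11}.

\subsection{AI Disclosure}
The results, proofs and text of this paper were produced by an AI system. They have not been refereed.

\subsection{Preliminaries}
For pairwise disjoint sets $A,B,C$, define
\[
f(A\mid C):=f(A\cup C)-f(C),\qquad I_f(A;B\mid C):=f(A\mid C)-f(A\mid B\cup C).
\]
We omit $C$ when it is empty and the subscript when it is clear. By submodularity, $f(A\mid C)$ is non-increasing in $C$, and so $I\ge0$. The quantity $I$ is symmetric in $A$ and $B$, and it satisfies the \emph{chain rule}
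$I(A;B\cup B'\mid C)=I(A;B\mid C)+I(A;B'\mid B\cup C)$.
Consequently, if $A',A''$ are disjoint subsets of $A$ and $B',B''$ are disjoint subsets of $B$, then
\begin{equation}\label{eq:mono}
I(A';B'\mid C\cup A''\cup B'')\le I(A;B\mid C).
\end{equation}
The cost of any family of disjoint sets $A_i$ is $\sum_i f(A_i)-f(\bigcup_i A_i)$. If a family $\mathcal A$ is split into subfamilies $\mathcal A'$ and $\mathcal A''$ with unions $X$ and $Y$, then
\begin{equation}\label{eq:split}
c_f(\mathcal A)=c_f(\mathcal A')+c_f(\mathcal A'')+I(X;Y).
\end{equation}
In particular, $I(V_l;V-V_l)\le c_f(P)$ for every part $V_l$ of $P$.

For disjoint $R,U\subseteq V$, the \emph{minor} obtained by \emph{conditioning on} $R$ and \emph{deleting} $U$ is the submodular function $g(Z):=f(Z\mid R)$ on $V-R-U$. We write $c_g(P)$ for the cost under $g$ of the sets $V_l-R-U$. The only external result we use is that a submodular function given by a value oracle can be minimized in strongly polynomial time \cite{Sch00}.

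\paragraph{States.}
A \emph{state} is a partition of $V$ into \emph{blocks}, together with a \emph{list} $\Lambda(x)\subseteq[q]$ of labels for each block $x$. We identify a set of blocks with its union when it is the argument of a function. The state is \emph{valid} for $P$ if every block $x$ lies in a part $V_i$ with $i\in\Lambda(x)$. In the \emph{initial state}, all blocks are singletons and all lists equal $[q]$.

We change a state only by shrinking lists and merging blocks. A merged block receives the intersection of the lists. To \emph{fix} a block is to shrink its list to one label. The \emph{label graph} has vertex set $[q]$ and an edge $il$ whenever some list contains both $i$ and $l$.

The \emph{candidates} of a state are its blocks and the sets $\bigcup\{x:\Lambda(x)\subseteq J\}$ for $J\subseteq[q]$, excluding $\emptyset$ and $V$. If the state is valid and its label graph is disconnected, then a component $J$ gives a candidate that is a union of parts of $P$.

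\section{Replacing Parts by Blocks}
Fix a state that is valid for $P$, and a rooted tree on $[q]$. Number the parts so that the root is $1$ and each $i\ge2$ has a parent $p(i)<i$.

A \emph{selection} is a tuple $U=(u_2,\dots,u_q)$ of blocks with $u_i\subseteq V_i$. It defines the $q$-partition $Q(U):=(V-U,u_2,\dots,u_q)$ and the sets $W_1:=V_1$ and $W_i:=V_i-u_i$. The selection is \emph{admissible} if, for every $i\ge2$ and every objective $f\in\{f_1,\dots,f_k\}$, there is a block $r_i\subseteq W_i$ with
\begin{equation}\label{eq:adm}
I_f(r_i;W_{p(i)})\ge I_f(u_i;W_{p(i)}).
\end{equation}
The block $r_i$ may depend on $f$. Condition \eqref{eq:adm} fails only if $u_i$ is the unique maximizer of $I_f(\cdot\,;W_{p(i)})$ among the blocks of $V_i$. So, once $W_{p(i)}$ is determined, at most $k$ choices of $u_i$ are ruled out.

\begin{lemma}\label{lem:exchange}
Let $U$ be admissible, let $f$ be an objective, and let $R=\{r_2,\dots,r_q\}$ satisfy \eqref{eq:adm}. Put
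\[
\mu_i:=f(u_i\mid W_{p(i)})-f(u_i\mid W_i),\qquad s:=c_f(P)-c_f(Q(U))+\sum_{i\ge2}\mu_i .
\]
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item If $g$ is obtained from $f$ by conditioning on $R$ and deleting $U$, then $0\le c_g(P)\le s$.
\item Let $i\ge 2$, let $X^\circ$ be the union of the sets $W_l$ in the subtree of $i$, and let $Y$ be the union of the other sets $W_l$. Then $I(X^\circ;Y)\le I(u_i;W_{p(i)})+s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $c^\circ:=c_f(W_1,\dots,W_q)$. Expanding the definitions gives $c_f(P)-c_f(Q(U))=c^\circ-\sum_{i}I(u_i;W_i)$ and $\mu_i=I(u_i;W_i)-I(u_i;W_{p(i)})$. Hence
\begin{equation}\label{eq:s}
s=c^\circ-\sum_{i\ge2}I(u_i;W_{p(i)}).
\end{equation}

(i) Let $r_1:=\emptyset$ and $R_{<i}:=\bigcup_{l<i}r_l$. Then
\[
c^\circ-c_g(P)=\sum_l\bigl(f(W_l)-f(W_l-r_l\mid R)\bigr)-f(R)
=\sum_{i}I(r_i;R_{<i})+\sum_l I(W_l-r_l;R-r_l\mid r_l).
\]
By the chain rule, the $l$th term of the last sum is at least $\sum_{i>l}I(W_l-r_l;r_i\mid R_{<i})$. Keep only the terms with $l=p(i)$. This gives
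\[
c^\circ-c_g(P)\ge\sum_{i\ge2}I(r_i;R_{<i}\cup W_{p(i)})\ge\sum_{i\ge2}I(r_i;W_{p(i)}).
\]
Now apply \eqref{eq:adm} and \eqref{eq:s}.

(ii) Removing the edge between $i$ and $p(i)$ leaves two trees. Within each of them, add the sets $W_l$ in increasing order and apply \eqref{eq:split}. We get
$c^\circ\ge I(X^\circ;Y)+\sum_{l\ne1,i}I(W_l;W_{p(l)})$.
Since $r_l\subseteq W_l$, condition \eqref{eq:adm} gives $I(W_l;W_{p(l)})\ge I(u_l;W_{p(l)})$. The claim follows from \eqref{eq:s}.
\end{proof}

\section{Tests and Contractions}
In this section the state is valid for $P$, and $g$ is a submodular function on a set $N$ of blocks with $g(\emptyset)=0$. We write $I$ for $I_g$ and $V_l$ for the set of blocks of $N$ in the $l$th part.

\subsection{Tests}
Given a \emph{reference set} $O\subseteq N$, define three functions on the subsets $Z\subseteq N-O$:
\[
\phi_1(Z):=I(Z;O),\qquad \phi_2(Z):=I(Z;O\mid N-O-Z),\qquad
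\phi_3(Z):=\min_{Z\subseteq Z'\subseteq N-O}I(Z';N-Z').
\]
All three are non-negative, non-decreasing and computable in polynomial time. The function $\phi_3$ is also submodular: apply submodularity of $Z'\mapsto I(Z';N-Z')$ to two minimizers. For a block $x\notin S\cup O$, the chain rule gives
\begin{equation}\label{eq:inc}
\phi_1(S+x)-\phi_1(S)=I(x;O\mid S),\qquad \phi_2(S+x)-\phi_2(S)=I(x;O\mid N-O-S-x).
\end{equation}

Let $\phi$ be one of the three functions. An \emph{$L$-test} for $\phi$ consists of a set $S\subseteq N-O$ of at most $L$ blocks and two blocks $a,b\in N-O$. A block $x\in N-O$ \emph{passes} if $\phi(x)\le\phi(a)$ and $\phi(S+x)\le\phi(S+b)$. Otherwise it \emph{fails}.

\begin{lemma}\label{lem:test}
For every non-empty $W\subseteq N-O$ there is an $L$-test with $S\subseteq W$ such that all blocks of $W$ pass, and every block $x$ that passes satisfies
\[
\phi(S+x)-\phi(S)\le\frac{\phi(W)-\phi(x)}{L}.
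\]
\end{lemma}

\begin{proof}
Let $a\in W$ maximize $\phi(a)$. Starting from $\{a\}$, add $L$ times a block of $W$ that increases $\phi$ the most, allowing repetitions. The increases sum to at most $\phi(W)-\phi(a)$. Take the step with the smallest increase. Let $S$ be the set before this step and let $b$ be the block added. All blocks of $W$ pass. If $x$ passes, then its increase is at most $(\phi(W)-\phi(a))/L$, and $\phi(a)\ge\phi(x)$.
\end{proof}

If $W=V_p-O$, then deleting $p$ from the list of every failing block keeps the state valid.

\subsection{Contractions}
Assume that $c_g(P)\le\sigma$, and fix a linear order on $N$. Let $C,D\subseteq N$ be disjoint and put $M:=N-C-D$. Let $M_{<v}$ be the set of blocks of $M$ that precede $v$. For distinct $z,v\in M$, define
\[
w(z,v):=I\bigl(z;v\mid C\cup(M_{<v}-z)\bigr),
\]
and let $w(z,z):=0$. By the chain rule,
\begin{equation}\label{eq:deg}
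\deg(z):=\sum_{v\in M}w(z,v)=I(z;M-z\mid C)=g(z\mid C)-g(z\mid N-D-z).
\end{equation}

The next two quantities depend on $P$ and are used only in the analysis. Let $\kappa_v$ be the largest value of $w(z,v)$ over the blocks $z\in M$ outside the part of $v$, or $0$ if there is none. Let
\[
\loss(z):=\sum_{v\in M}\min\{w(z,v),\kappa_v\}.
\]
For $v\in V_l\cap M$, inequality \eqref{eq:mono} gives $\kappa_v\le I(N-V_l;v\mid (C\cup M_{<v})\cap V_l)$. These bounds sum over $v$ to $I(N-V_l;V_l\cap M\mid C\cap V_l)\le\sigma$. Therefore
\begin{equation}\label{eq:kappa}
\sum_{v\in M}\kappa_v\le q\sigma .
\end{equation}

Let $\Delta>0$ and let $\Gamma$ be a positive integer. The \emph{$(\Delta,\Gamma)$-contraction} is the following random operation. Take a prime $\pi\in[8n\Gamma,16n\Gamma]$ and a uniformly random \emph{seed} $(\alpha,\beta)\in\mathbb Z_\pi^2$. Give the $t$th block $v$ of $M$ the threshold $\theta_v:=\Gamma\Delta\cdot((\alpha+\beta t)\bmod\pi)/\pi$. Then merge $z$ with $v$ for all pairs with $w(z,v)>\theta_v$.

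\begin{lemma}\label{lem:contract}
Suppose that $\Gamma\Delta\ge8(q\sigma+\Delta)$. Let $G\subseteq M$ be a non-empty set of blocks, each with $\deg(x)-\loss(x)\ge\Delta$. With probability at least $1/(8\Gamma)$, the contraction keeps the state valid and at least $|G|/(8\Gamma)$ blocks of $G$ are merged with another block.
\end{lemma}

\begin{proof}
The thresholds are pairwise independent. Each lies in a given subinterval of $[0,\Gamma\Delta)$ of length $\ell$ with probability within $1/\pi$ of $\ell/(\Gamma\Delta)$. Call $v$ \emph{bad} if $\theta_v<\kappa_v$. If no block is bad, then the state stays valid. By \eqref{eq:kappa}, the probabilities of being bad sum to at most $1/8+n/\pi\le1/4$.

Fix $x\in G$. Choose numbers $0\le\ell_v\le\max\{w(x,v)-\kappa_v,0\}$ with sum $\Delta$. Let $H_v$ be the event $\kappa_v\le\theta_v<\kappa_v+\ell_v$. Under $H_v$, the block $v$ is not bad and $x$ is merged with $v$. The sum $\lambda:=\sum_v\Pr[H_v]$ lies between $7/(8\Gamma)$ and $9/(8\Gamma)$, and $\lambda\le1/4$ because $\Gamma\ge 8$.

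Condition on $H_v$. By pairwise independence and a union bound, with probability at least $1/2$ no other block is bad and no other event $H_{v'}$ occurs. The resulting events are disjoint for different $v$. Hence, with probability at least $\lambda/2\ge1/(4\Gamma)$, the state stays valid and $x$ is merged.

Let $\xi$ be the fraction of $G$ that is merged if the state stays valid, and let $\xi:=0$ otherwise. Then $\xi\le1$ and $\mathbb E\,\xi\ge1/(4\Gamma)$. Thus $\Pr[\xi\ge1/(8\Gamma)]\ge1/(8\Gamma)$.
\end{proof}

It remains to choose $C$ and $D$ so that losses are small. An \emph{$L$-sample} from a set $\cX\subseteq N$ is drawn as follows. Choose distinct blocks $x_1,\dots,x_L,y_1,\dots,y_L\in\cX$ uniformly at random, and independently choose uniform $s,t\in[L]$. Put $x:=x_s$, $y:=y_t$,
\[
C:=\{x_a:a<s\}\cup\{y_a:a<t\},\qquad D:=\{x_a:a>s\}\cup\{y_a:a>t\}.
\]
Given $(C,D)$, the pair $(x,y)$ is a uniformly random pair of distinct blocks of $\cX':=\cX-C-D$. Let $G_1:=\{x_1,\dots,x_L\}$ and $G_2:=\{y_1,\dots,y_L\}$. The sample is \emph{separable} if some set $Z$ with $G_1\subseteq Z\subseteq N-G_2$ has $I(Z;N-Z)\le2\sigma$.

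\begin{lemma}\label{lem:loss}
Suppose that $|\cX|\ge4qL$ and that an $L$-sample from $\cX$ is separable with probability at least $1-1/(qL)$. Then $\mathbb E[\loss(x)]\le\sigma\sqrt{6q/L}$.
\end{lemma}

\begin{proof}
Put $o(z,z'):=\sum_{v\in M}\min\{w(z,v),w(z',v),\kappa_v\}$. This is at most $q\sigma$ by \eqref{eq:kappa}. Condition on the $2L$ blocks of a separable sample, and fix a set $Z$ that separates them. Then
\[
o(x,y)\le\sum_{v\in M-Z}w(x,v)+\sum_{v\in M\cap Z}w(y,v).
\]
To bound the first sum, condition also on $t$ and let $C':=\{y_a:a<t\}$. The sets $M-Z$ and $E_v:=M_{<v}-x_s$ do not depend on $s$. For $v\in M-Z$, the chain rule and \eqref{eq:mono} give
\[
L\cdot\mathbb E_s[w(x,v)]=\sum_{s=1}^L I\bigl(x_s;v\mid \{x_a:a<s\}\cup C'\cup E_v\bigr)
=I(G_1;v\mid C'\cup E_v)\le I\bigl(Z;v\mid C'\cup(E_v-Z)\bigr).
\]
Summed over $v\in M-Z$, the right side equals $I(Z;M-Z\mid C')\le2\sigma$. So the first sum has mean at most $2\sigma/L$. By symmetry, so does the second. Including the samples that are not separable, we get $\mathbb E[o(x,y)]\le5\sigma/L$.

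Now fix $(C,D)$. Let $a_v(\theta)$ be the fraction of blocks $z\in\cX'$ with $w(z,v)>\theta$. The average loss over $\cX'$ is $\sum_v\int_0^{\kappa_v}a_v(\theta)\,d\theta$. The average of $o$ over $\cX'\times\cX'$ is $\sum_v\int_0^{\kappa_v}a_v(\theta)^2\,d\theta$. The diagonal pairs contribute at most $q\sigma/|\cX'|\le\sigma/L$ to the latter average. By Cauchy--Schwarz and \eqref{eq:kappa},
\[
\mathbb E[\loss(x)\mid C,D]^2\le q\sigma\,\bigl(\mathbb E[o(x,y)\mid C,D]+\sigma/L\bigr).
\]
Take expectations and apply Jensen's inequality.
\end{proof}

\section{Quasi-Polynomial Time Algorithm}
In this section we prove Theorem~\ref{thm:qp}. Let
\[
L:=10^4q^3,\qquad \Gamma:=40q^2,\qquad \eta:=\frac1{2qL^2},\qquad h:=16kq^2L,\qquad \gamma:=\frac{\eta}{4kq}.
\]
A \emph{small minor} is obtained from one of the objectives by conditioning on at most $q$ blocks and deleting at most $q$ blocks. The \emph{successors} of a state are the results of the following moves, over all choices. States with an empty list are discarded.
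\begin{description}[leftmargin=2em]
\item[Fix.] Fix one block.
\item[Separate.] For labels $i\neq l$, delete $i$ from every list that contains $l$.
\item[Test.] Choose a small minor, a reference set of at most $3L$ blocks, a function $\phi\in\{\phi_1,\phi_2,\phi_3\}$, an $L$-test and a label $p$. Delete $p$ from the list of every failing block.
\item[Contract.] Choose a small minor, disjoint sets $C,D$ with at most $2L$ blocks in total, a block $x_0$ of positive degree and a seed. Apply the $(\deg(x_0)/2,\Gamma)$-contraction with this seed.
\end{description}

\begin{algorithm}[H]
\caption{Pareto-List$(V,f_1,\dots,f_k,q)$}
\begin{enumerate}[leftmargin=2em]
\item If $q>|V|$, return the empty list. If $q=1$, return the partition $(V)$.
\item Generate all states reachable from the initial state in at most $q^2(2+\gamma^{-1}\ln n)$ moves.
\item For every candidate $X$ of one of these states and every $q'\in[q-1]$, recurse on $X$ with $q'$ parts and on $V-X$ with $q-q'$ parts, using the restrictions of the objectives.
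\item Return all partitions obtained by combining an output for $(X,q')$ with an output for $(V-X,q-q')$.
\end{enumerate}
\end{algorithm}

\subsection{Correctness}
Fix a $q$-partition $P$. A state is \emph{terminal} if one of its candidates is a union of parts of a $q$-partition that dominates $P$. For a valid state and labels $i\ne l$, let
\[
T_{il}:=\{\text{blocks }x\subseteq V_i:\ l\in\Lambda(x)\}.
\]
Moves that preserve validity never increase $|T_{il}|$ and never add an edge to the label graph. A block of $T_{il}$ after such a move is a union of blocks of $T_{il}$ before it. So if $a$ blocks of $T_{il}$ are merged with other blocks, then $|T_{il}|$ drops by at least $a/2$.

\begin{lemma}[Progress]\label{lem:progress}
Every valid state that is not terminal has a valid successor in which either the label graph has fewer edges, or some non-empty set $T_{il}$ has shrunk to at most $1-\gamma$ times its size.
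\end{lemma}

\begin{proof}
Suppose that $il$ is an edge of the label graph and $|T_{il}|<h$. If $T_{il}$ is empty, then Separate is valid and removes the edge. Otherwise we fix one block of $T_{il}$ to $i$, which suffices because $1/h\ge\gamma$. So assume that $|T_{il}|\ge h$ for both orientations of every edge. The label graph is connected, since the state is not terminal. Choose a rooted spanning tree of it.

\medskip\noindent\emph{Step 1: choosing an objective and a minor.}
Consider the selections $U\in\prod_{i\ge2}T_{i,p(i)}$. At most a $qk/h\le1/2$ fraction of them are not admissible. No partition $Q(U)$ dominates $P$, because its part $u_2$ is a candidate. So for each admissible $U$ we can pick an objective $j$ with $c_j(Q(U))>c_j(P)$, and then an index $i$ that maximizes $\mu_i$ for $f_j$. In the notation of Lemma~\ref{lem:exchange}, we have $0\le s<\sum_l\mu_l$. Hence $\mu_i>0$ and $s\le q\mu_i$.

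By averaging, we can fix a pair $(j,i)$ and the blocks $u_l$ for $l\ne i$ with the following property. Writing $p:=p(i)$, there is a set $\cX_0\subseteq T_{ip}$ of size at least $|T_{ip}|/(2kq)$ such that every choice $u_i\in\cX_0$ gives an admissible selection with the pair $(j,i)$.

From now on, $f:=f_j$ and $I:=I_f$. Let $V':=V-\bigcup_{l\ne1,i}u_l$ and $W:=V_p\cap V'$. Let $X$ consist of the elements of $V'$ whose part is in the subtree of $i$, and let $Y:=V'-X$. Then $V_i\subseteq X$ and $W\subseteq Y$. For $x\in\cX_0$, put
\[
\mu(x):=f(x\mid W)-f(x\mid V_i-x)>0.
\]
Lemma~\ref{lem:exchange}(ii) gives
\begin{equation}\label{eq:star}
I(X-x;Y)\le I(x;W)+q\mu(x)\qquad\text{for all }x\in\cX_0.
\end{equation}

Let $u\in\cX_0$ minimize $\mu$, and put $\delta:=\mu(u)$ and $\sigma:=q\delta$. Let $U$ be the selection with $u_i=u$. Let $R$ satisfy \eqref{eq:adm} for $U$ and $f$, and write $r:=r_i$. Let $g$ be the minor that conditions on $R$ and deletes $U$. Lemma~\ref{lem:exchange}(i) gives $c_g(P)\le\sigma$. Since $I(r;Y)\ge I(r;W)\ge I(u;W)$, inequality \eqref{eq:star} for $u$ gives
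\begin{equation}\label{eq:star2}
I(X-u-r;Y\mid r)=I(X-u;Y)-I(r;Y)\le\sigma .
\end{equation}
Put $\cX:=\cX_0-\{u,r\}$. Then $|\cX|\ge|T_{ip}|/(4kq)\ge4qL$.

We will apply Lemma~\ref{lem:test} several times, always to the set of all blocks of $V_p$ in the domain of $\phi$. This set is non-empty because $|T_{pi}|\ge h$. Each resulting test defines a valid Test move with label $p$. If at least $\eta|\cX|\ge\gamma|T_{ip}|$ blocks of $\cX$ fail one of these tests, we are done. So \emph{assume that each of these tests is failed by fewer than $\eta|\cX|$ blocks of $\cX$}.

\medskip\noindent\emph{Step 2: choosing $C$ and $D$.}
Draw an $L$-sample from $\cX$, and condition on $G_2$. Apply Lemma~\ref{lem:test} to the function $\phi_3$ of $g$ with reference set $G_2$. On the blocks of $V_p$, this function has value at most $c_g(P)\le\sigma$. Hence $\phi_3(S)\le\sigma$, and adding a passing block to $S$ increases $\phi_3$ by at most $\sigma/L$.

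Each block of $G_1$ fails with probability at most $2\eta$. So all of them pass with probability at least $1-1/(qL)$. In that case $\phi_3(S\cup G_1)\le2\sigma$ by submodularity, and the sample is separable. Lemma~\ref{lem:loss}, applied to $g$, gives $\mathbb E[\loss(x)]\le\sigma\sqrt{6q/L}$.

Let $B:=(R\cap X)\cup C$ and $e(x):=I(x;R\cap Y\mid B)$. Condition on everything except the index $s$, and let $C':=C\cap G_2$. By the chain rule, \eqref{eq:mono} and \eqref{eq:star2},
\[
L\cdot\mathbb E_s[e(x)]=I\bigl(G_1;R\cap Y\mid(R\cap X)\cup C'\bigr)\le\sigma .
\]
By the choice of $L$, we get $\mathbb E[\loss(x)+e(x)]\le\delta/16$. Fix $(C,D)$ for which the average over $\cX'=\cX-C-D$ obeys the same bound. Then at least three quarters of the blocks $x\in\cX'$ satisfy
\begin{equation}\label{eq:small}
\loss(x)+e(x)\le\delta/4 .
\end{equation}

\medskip\noindent\emph{Step 3: most blocks have large degree.}
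We use two more tests, both for the restriction of $f$ to $V'$. In both, the blocks of $V_p$ in the domain form the set $W$. Let $x\in\cX'$, and note that $\sigma\le q\mu(x)$.

The first test uses $\phi_1$ with reference set $B$. Since $B\subseteq X-x$, inequality \eqref{eq:star} gives $\phi_1(W)\le I(x;W)+q\mu(x)$. Since $r\in B$, the chain rule and \eqref{eq:star2} give
\[
\phi_1(x)\ge I(x;r)\ge I(x;Y)-I(x;Y\mid r)\ge I(x;W)-\sigma .
\]
So $\phi_1(W)-\phi_1(x)\le2q\mu(x)$. Let $S\subseteq W$ be the set in the test. If $x$ passes, then by \eqref{eq:inc},
\begin{equation}\label{eq:upper}
f(x\mid W)\le f(x\mid S)\le f(x\mid B)+I(x;B\mid S)\le f(x\mid R\cup C)+e(x)+\frac{2q\mu(x)}L .
\end{equation}

The second test uses $\phi_2$ with reference set $B':=D+u\subseteq X-x$. We have
\[
\phi_2(W)\le\phi_2(Y)=I(X;Y)-I(X-B';Y)\le I(X;Y)-I(x;W).
\]
Expanding $I(x;Y\cup u\mid X-x-u)$ by the chain rule in its two possible orders gives the second inequality below:
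\[
\phi_2(x)\ge I(x;u\mid V'-x-u)\ge I(x;Y\mid X-x)-I(x;Y\mid X-x-u).
\]
The last term is at most $\sigma$ by \eqref{eq:mono} and \eqref{eq:star2}. By \eqref{eq:star},
\[
I(x;Y\mid X-x)=I(X;Y)-I(X-x;Y)\ge I(X;Y)-I(x;W)-q\mu(x).
\]
So again $\phi_2(W)-\phi_2(x)\le2q\mu(x)$. Let $S'\subseteq W$ be the set in the test. If $x$ passes, then by \eqref{eq:inc},
\begin{equation}\label{eq:lower}
\begin{aligned}
f(x\mid V_i-x)\ge f(x\mid V'-S'-x)&=f(x\mid V'-B'-S'-x)-I(x;B'\mid V'-B'-S'-x)\\
&\ge f(x\mid V'-B'-x)-\frac{2q\mu(x)}L .
\end{aligned}
\end{equation}

By \eqref{eq:deg}, the degree of $x$ for $g$, $C$ and $D$ is $\deg(x)=f(x\mid R\cup C)-f(x\mid V'-B'-x)$. Subtract \eqref{eq:lower} from \eqref{eq:upper} and use $L\ge16q$. Every $x\in\cX'$ that passes both tests then satisfies
\begin{equation}\label{eq:large}
\deg(x)+e(x)\ge\tfrac34\mu(x)\ge\tfrac34\delta .
\end{equation}

\medskip\noindent\emph{Step 4: contracting.}
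Let $G$ be the set of blocks of $\cX'$ that satisfy \eqref{eq:small} and \eqref{eq:large}. Then $|G|\ge\frac34(|\cX|-2L)-2\eta|\cX|\ge|\cX|/2$. For $x\in G$ we have $\deg(x)-\loss(x)\ge\delta/2\ge\loss(x)$, and so $\deg(x)-\loss(x)\ge\deg(x)/2$.

Let $x_0\in G$ have minimum degree, and put $\Delta:=\deg(x_0)/2\ge\delta/4$. Then $\sigma\le4q\Delta$, so $8(q\sigma+\Delta)\le\Gamma\Delta$. By Lemma~\ref{lem:contract}, some seed gives a valid Contract move that reduces $|T_{ip}|$ by at least $|\cX|/(32\Gamma)\ge\eta|\cX|\ge\gamma|T_{ip}|$.
\end{proof}

\begin{lemma}\label{lem:correct}
Every $q$-partition $P$ is dominated by a partition returned by Pareto-List.
\end{lemma}

\begin{proof}
We use induction on $q$. The case $q=1$ is trivial. For $q\ge2$, follow Lemma~\ref{lem:progress} from the initial state. The label graph loses an edge at most $q^2$ times. Each set $T_{il}$ shrinks by the factor $1-\gamma$ at most $1+\gamma^{-1}\ln n$ times before it is empty. So Step~2 of the algorithm generates a terminal state.

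Hence some candidate $X$ is the union of $q'\in[q-1]$ parts of a partition $P'$ that dominates $P$. By induction, the recursive calls return partitions that dominate the restrictions of $P'$ to $X$ and to $V-X$. By \eqref{eq:split}, their combination dominates $P'$.
\end{proof}

\subsection{Runtime}
A move is specified by an objective, $O(L)$ blocks with their roles, at most two labels and possibly a seed. So a state has $k\,n^{O(q^3)}$ successors, each computable in polynomial time. Since $1/\gamma=O(kq^8)$, the search has depth $O(kq^{10}\log n)$. One call therefore generates at most $H=(kn)^{O(kq^{13}\log n)}$ pairs $(X,q')$. By induction on $q$, the output has at most $H^{q-1}$ partitions, and the total time is $H^{O(q)}$. Together with Lemma~\ref{lem:correct}, this proves Theorem~\ref{thm:qp}.

\section{PTAS}
In this section we prove Theorem~\ref{thm:ptas}. An additive error of $\varepsilon b_j$ lets us work with the single function $F:=\sum_jf_j/b_j$ and dispense with small minors. It also lets us guess only a constant number of blocks in the whole run. All tests, degrees and losses below refer to $F$. Since conditional information is non-negative, $I_{f_j}\le b_jI_F$ for all arguments. Let
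\[
\sigma:=2k,\qquad \Delta:=\frac{\varepsilon}{4q^2},\qquad L:=\Bigl\lceil\frac{384\,q\sigma^2}{\Delta^2}\Bigr\rceil,\qquad \tau:=\frac\sigma L\le\Delta,\qquad \Gamma:=\Bigl\lceil\frac{8q\sigma}\Delta\Bigr\rceil+8 .
\]
We write $\mathrm{poly}$ for a quantity bounded by $(kq/\varepsilon)^{O(1)}$.

\paragraph{Algorithm outline.}
Let $T^*_{il}$ be the set of blocks whose list contains both $i$ and $l$. Unlike $T_{il}$, this set is known to the algorithm. Let $K_l$ be the union of the blocks with list $\{l\}$, and let $K:=\bigcup_lK_l$. Let $\Psi_l:=\phi_1+\phi_2+\phi_3$ with reference set $K-K_l$. For a block $z$ outside $K$, put $\gain_l(z):=\Psi_l(K_l+z)-\Psi_l(K_l)$.

The subroutine \emph{Filter} repeatedly tosses a fair coin. On heads, it fixes a random block to a random label. On tails, it simultaneously deletes $l$ from $\Lambda(z)$ for all labels $l$ and all blocks $z$ outside $K$ with $\gain_l(z)>\tau$, and it stops. The algorithm returns FAIL if there are more than $3qL$ heads in total, if a list becomes empty, or if a step cannot be carried out.

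\begin{algorithm}[H]
\caption{Approx-Split$(V,f_1,\dots,f_k,b_1,\dots,b_k,q)$}
Start from the initial state, and perform a uniformly random number of rounds between $0$ and $\mathrm{poly}\cdot\log n$. Then return a uniformly random candidate. In each round, choose a rooted tree on $[q]$, a non-root vertex $i$ with parent $p$, and one of the following moves. All choices are uniformly random.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item Fix the first block of $T^*_{ip}$ to some label.
\item Choose $L$ distinct blocks of $T^*_{ip}$, fix each to some label, and run Filter.
\item Draw $(C,D)$ as an $L$-sample from $T^*_{ip}$, and apply the $(\Delta,\Gamma)$-contraction.
\item For each non-root vertex $l$, draw $(C_l,D_l)$ as an $L$-sample from $T^*_{l,p(l)}$. Let $A_l$ be the set of the other blocks of $T^*_{l,p(l)}$ that have degree below $2\Delta$ for $(C_l,D_l)$. Fix the blocks of all sets $C_l\cup D_l$ to some labels, and run Filter. Let $A'_l$ be the set of blocks of $A_l$ that remain in $T^*_{l,p(l)}$. Then either do nothing more, or split $A'_i$ into $k+1$ groups of nearly equal size and delete $i$ from the lists in one group.
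\end{enumerate}
\end{algorithm}

\subsection{Correctness and Runtime Analysis}
Fix a $q$-partition $P$ with $c_j(P)\le2b_j$ for all $j$, so that $c_F(P)\le\sigma$. A state is \emph{$\varepsilon$-terminal} if one of its candidates is a union of parts of a $q$-partition $P'$ with $c_j(P')\le c_j(P)+\varepsilon b_j/q$ for all $j$.

The \emph{ideal} execution of Filter is the following. As long as there are a label $l$ and a block $z\subseteq V_l$ outside $K$ with $\gain_l(z)>\tau$, it fixes the first such block to $l$. When there is none, it gets tails. This execution preserves validity. For the set $K$ at the time of tails, every block whose list still has at least two labels lies outside $K$ and has $\gain_l\le\tau$ for each label $l$ in its list.

\begin{lemma}\label{lem:heads}
In a run in which all states are valid and all executions of Filter are ideal, there are at most $3qL$ heads.
\end{lemma}

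\begin{proof}
The sets $K_l\subseteq V_l$ and $K-K_l\subseteq V-V_l$ only grow. By \eqref{eq:mono} and the definition of $\phi_3$, each of the three terms of $\Psi_l(K_l)$ never decreases and is at most $I_F(V_l;V-V_l)\le\sigma$. Each head increases $\sum_l\Psi_l(K_l)$ by more than $\tau=\sigma/L$.
\end{proof}

\begin{lemma}\label{lem:round}
Start a round from a valid state that is not $\varepsilon$-terminal, and assume that Filter is executed ideally. With probability at least $e^{-\mathrm{poly}}$, the new state is valid, and either it is $\varepsilon$-terminal or some non-empty set $T^*_{il}$ has lost a $1/\mathrm{poly}$ fraction of its size.
\end{lemma}

\begin{proof}
The label graph is connected. Fix a rooted spanning tree of it. The algorithm chooses any prescribed tree, vertex, move, labels and group with probability at least $e^{-\mathrm{poly}}$. We always prescribe the true labels. If $|T^*_{i,p(i)}|<8qL$ for some $i$, then move (a) suffices. So assume that all these sets have at least $8qL$ blocks.

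Consider a non-root vertex $i$ with parent $p$, and let $m_i:=|T^*_{ip}|$. For some $l\in\{i,p\}$, the set $\cX$ of blocks of $T^*_{ip}$ outside $V_l$ has size at least $m_i/2\ge4qL$. A sample from $T^*_{ip}$ lies in $\cX$ with probability at least $4^{-2L}$. Conditioned on this event, it is distributed as a sample from $\cX$. So we may assume that the samples for $i$ are drawn from $\cX$.

Call a set $G_2\subseteq\cX$ of $L$ blocks \emph{effective} if move (b) with this set removes at least $m_i/(8qL^2)$ blocks from $T^*_{ip}$. If a random set $G_2$ is effective with probability at least $1/(2qL)$, we are done. Assume otherwise.

Condition on a set $G_2$ that is not effective, and imagine performing move (b) with it. Since $|\cX-G_2|\ge m_i/4$, all blocks of $G_1$ remain in $T^*_{ip}$ with probability at least $1-1/(2qL)$. In that case they have $\gain_l\le\tau$. By submodularity, $\phi_3(K_l\cup G_1)\le\sigma+L\tau=2\sigma$ for the reference set $K-K_l$, which contains $G_2$. Thus an $L$-sample from $\cX$ is separable with probability at least $1-1/(qL)$.

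Lemma~\ref{lem:loss} now gives $\mathbb E[\loss(x)]\le\Delta/8$. Apply Markov's inequality twice. With probability at least $1/2$ over $(C,D)$, at least three quarters of $\cX'$, and hence at least $m_i/4$ blocks, have loss at most $\Delta$. So one of the following events has probability at least $1/4$:
\begin{enumerate}[leftmargin=2em]
\item At least $m_i/8$ blocks of $T^*_{ip}$ have $\deg-\loss\ge\Delta$.
\item At least $m_i/8$ blocks of $T^*_{ip}$ have degree below $2\Delta$.
\end{enumerate}
If the first event has probability at least $1/4$ for some $i$, then move (c) suffices by Lemma~\ref{lem:contract}.

Otherwise we use move (d). With probability at least $4^{-q}$, we have $|A_i|\ge m_i/8$ for all $i$. If $|A'_i|\le m_i/16$ for some $i$, then $T^*_{i,p(i)}$ has already shrunk enough. If not, and some $A'_i$ has at most $k$ blocks in $V_i$, then one of its $k+1$ groups has none. Deleting $i$ from the lists in that group is valid and removes at least $\lfloor m_i/(16(k+1))\rfloor\ge m_i/(32(k+1))$ blocks from $T^*_{i,p(i)}$.

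In the remaining case, every $A'_i$ has at least $k+1$ blocks in $V_i$. Going down the tree, we can then choose an admissible selection $U$ with $u_i\in A'_i$. Let $x:=u_i$ and $p:=p(i)$, and let $K$ be as at the time of tails. Since $K_p\subseteq W_p$ and $W_i\subseteq V-K_p-x$, the number $\mu_i$ for the objective $f_j$ satisfies
\begin{align*}
\mu_i&\le f_j(x\mid K_p)-f_j(x\mid V-K_p-x)\\
&=I_{f_j}(x;K-K_p\mid K_p)+I_{f_j}(x;K-K_p\mid V-K-x)+\bigl(f_j(x\mid K)-f_j(x\mid V-K-x)\bigr).
\end{align*}
By \eqref{eq:inc}, the first two terms sum to at most $b_j\gain_p(x)\le\tau b_j$. Since $C_i\cup D_i\subseteq K$, the last term is at most $I_{f_j}(x;V-C_i-D_i-x\mid C_i)\le b_j\deg(x)\le2\Delta b_j$. So $\mu_i\le3\Delta b_j$.

Lemma~\ref{lem:exchange}(i) says that $s\ge0$. Hence $c_j(Q(U))\le c_j(P)+3q\Delta b_j\le c_j(P)+\varepsilon b_j/q$ for all $j$. The block $u_2$ is a candidate and a part of $Q(U)$, so the state is $\varepsilon$-terminal.
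\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
The sizes $|T^*_{il}|$ never increase. If Filter were always ideal, then by Lemma~\ref{lem:round} an $\varepsilon$-terminal state would be reached within $\mathrm{poly}\cdot\log n$ rounds with probability at least $n^{-\mathrm{poly}}$. Each such run has at most $3qL$ heads, by Lemma~\ref{lem:heads}, and at most one tail per round. So the real Filter reproduces it with probability at least $(2qn)^{-3qL}2^{-\mathrm{poly}\cdot\log n}$. The number of rounds and the candidate are also chosen correctly with probability at least $n^{-\mathrm{poly}}$. Thus, with probability at least $n^{-\mathrm{poly}}$, Approx-Split returns a union $X$ of parts of a partition $P'$ with $c_j(P')\le c_j(P)+\varepsilon b_j/q$ for all $j$.

The full algorithm calls Approx-Split, guesses the number of parts inside $X$, and recurses on $X$ and on $V-X$ with the same budgets. It makes $q-1$ calls in total. Suppose that some partition meets the budgets, and take it as the first target. By \eqref{eq:split}, each successful call increases the $j$th cost of the target by at most $\varepsilon b_j/q$. So every subproblem has a target of cost at most $2b_j$, as required. All calls succeed with probability at least $n^{-\mathrm{poly}}$, and then the final partition has cost at most $(1+\varepsilon)b_j$ for all $j$. The algorithm checks these inequalities and returns FAIL if one of them is violated. Every round takes polynomial time.
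\end{proof}

\section{Future Directions}
Is $k$-objective submodular $q$-partition solvable in polynomial time for all fixed $k$ and $q$, and does its Pareto front have polynomial size? Our exponent contains $\log n$ because each round guesses new blocks for its minor and its tests. In the PTAS all guesses are charged to one bounded potential. In the exact algorithm the scale $\sigma$ can drop in every round, and that argument no longer applies. A possible intermediate goal is an FPTAS.

\end{document}
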